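\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\hh}{\mathbb H}
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\ii}{\mathrm i}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\SL}{\widetilde{\mathrm{SL}}_2(\rr)}

\begin{document}

\title[The boundary CFT of $\phi^4$ on AdS$_2$]{The boundary conformal field theory of $\phi^4$ on two-dimensional Anti-de Sitter spacetime at arbitrary coupling}
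\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anti-de Sitter spacetime, holography, constructive quantum field theory, operator product expansion}

\begin{abstract}
We construct the $\phi^4$ model on two-dimensional Anti-de Sitter spacetime for every coupling constant and every physical mass above the Breitenlohner--Freedman bound, and prove that it induces a complete conformal field theory on the boundary. The Hamiltonian has discrete spectrum and obeys a Cardy-type bound. Every eigenstate defines a boundary operator, and the operator product expansion converges in all correlation functions. The weighted restriction of the bulk field to the boundary exists in Euclidean and in Lorentzian signature, and its connected Euclidean four-point function is strictly negative. The proofs rest on correlation inequalities and require no smallness of the coupling.
\end{abstract}

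\maketitle

\section{Introduction and summary of results}

\subsection{Introduction}
In its field-theoretic form, the AdS/CFT correspondence \cite{Ma98,Wi98} predicts that a quantum field theory on Anti-de Sitter spacetime induces a conformal field theory on the boundary. The prediction is specific. The Hamiltonian should have discrete spectrum. Each eigenstate should define a local operator on the boundary, and these operators should obey a convergent operator product expansion (OPE). The lightest of them should be a weighted restriction of the bulk field. These statements serve as axioms in the bootstrap approach to massive quantum field theory \cite{PPTRV17,LMPQZ26}. For a free field they can be checked by computation.

In this paper we prove all of them for an interacting model, the $\phi^4$ theory on AdS$_2$, at every value of the coupling constant.

\subsection*{Free and perturbative fields}
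Wrochna \cite{Wr17} constructed Hadamard two-point functions for Klein--Gordon fields on asymptotically AdS spacetimes and studied their restrictions to the boundary; see also \cite{DW19,GW22}. The main question left open in \cite{Wr17}, posed there in perturbative terms, is how to construct interacting theories and relate them to boundary conformal field theories. On exact AdS, D\"utsch and Rehren \cite{DR11} verified the existence of the boundary limit in one-loop examples, and there is an extensive physics literature on loop corrections, e.g.~\cite{BBMS22}.

\subsection*{Non-perturbative fields}
Bertola, Bros, Moschella and Schaeffer \cite{BBMS00} showed that the boundary limit of a Wightman field on AdS is conformally covariant, provided that it exists. The closest constructive work is that of Gottschalk and Thaler. In \cite{GT08} they defined the boundary functional of $P(\phi)_2$ models whose interaction is confined to a bounded region, and left the removal of this cutoff open. In \cite{GT13} they proved that for the exponential interaction their functional becomes trivial when the cutoff is removed. At finite coupling the boundary spectrum has been studied numerically \cite{HMPS21,Bh26}. We know of no earlier proof of discreteness of the spectrum, or of convergence of the boundary OPE, for the $\phi^4$ model.

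\subsection{Setup}
The universal cover of AdS$_2$ is the interior of $X=\rr_t\times[0,\pi]_\theta$, with metric $(dt^2-d\theta^2)/\sin^2\theta$. Setting $\tau=\ii t$ leads to the hyperbolic plane
\[
\hh=\{z=y+\ii x=e^{\tau+\ii\theta}:\ x>0\},\qquad \frac{dx^2+dy^2}{x^2}=\frac{d\tau^2+d\theta^2}{\sin^2\theta}.
\]
We write $dz$ for the area measure and $\cL$ for the positive Laplacian. For $s>\frac12$, $G_s$ is the kernel of $(\cL+s(s-1))^{-1}$. A mass squared $\nu^2-\frac14$ with $\nu>0$ (the Breitenlohner--Freedman bound) corresponds to the exponent
\[
\Delta=\tfrac12+\nu,
\]
which is denoted $\nu_+$ in \cite{Wr17}.

For a Lipschitz domain $\Lambda\Subset\hh$, let $\mu^0_\Lambda$ be the Gaussian measure whose covariance $C_\Lambda$ is the Dirichlet Green function of $\cL$. For $\lambda>0$ and $a\in\rr$ we set
\begin{equation}\label{measure}
d\mu_\Lambda=Z_\Lambda^{-1}\exp\Big(-\int_\Lambda\big(\tfrac\lambda4\wick{\phi^4}+\tfrac a2\wick{\phi^2}\big)dz\Big)d\mu^0_\Lambda,
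\end{equation}
with Wick ordering relative to $G_1$.

Let $D=\{z\in\hh:|z|<1\}$ and $\vartheta z=1/\bar z$. Suppose that $\mu$ is an isometry invariant measure which is reflection positive with respect to $\vartheta$. The Osterwalder--Schrader construction gives a Hilbert space $\cH$, a vector $[F]\in\cH$ for each function $F$ of the field in $D$, a vacuum $\Omega=[1]$, and a Hamiltonian $H\ge0$ such that the dilation $z\mapsto\epsilon z$ acts as $\epsilon^H$.

We denote by $V_\delta$ the irreducible unitary representation of $\SL$ in which $H$ has spectrum $\delta+\mathbb N_0$. Its lowest eigenvector is called \emph{primary}, of dimension $\delta$.

\subsection{Main results}
The first result concerns the bulk theory and its spectrum.

\begin{theorem}[See Thms.~\ref{thm:trace} \& \ref{thm:mass}]\label{main1}
For every $\lambda>0$ and $\nu>0$ there is $a\in\rr$ such that $\mu_\Lambda$ converges, as $\Lambda\uparrow\hh$, to an isometry invariant, reflection positive measure $\mu$ with the following properties. The operator $e^{-\beta H}$ is trace class for all $\beta>0$, and
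\begin{equation}\label{cardy}
\limsup_{\beta\to0}\,\beta\log\Tr e^{-\beta H}\le\pi^2/6 .
\end{equation}
Moreover $\cH=\mathbb C\Omega\oplus\bigoplus_jV_{\delta_j}$ with $\Delta=\delta_1\le\delta_2\le\cdots$. The two-point function of $\mu$ equals $\sum_j\rho_jG_{\delta_j}$, where $\rho_j\ge0$, $\rho_1>0$ and $\sum_j\rho_j=1$.
\end{theorem}

The constant in \eqref{cardy} is the one in Cardy's formula for central charge one. The next theorem is our main result.

\begin{theorem}[See Thms.~\ref{thm:ope}, \ref{thm:nongauss} \& \ref{thm:lorentz}]\label{main2}
In the setting of Theorem \ref{main1}, there are correlation functions $\langle\psi_1(y_1)\cdots\psi_n(y_n)\rangle$, defined for all eigenvectors $\psi_j$ of $H$ and distinct points $y_j\in\rr$. They are multilinear, symmetric, smooth and reflection positive, and they satisfy the following.
\begin{enumerate}
\item If $\psi_j$ is primary of dimension $E_j$, then for $g\in\mathrm{PSL}_2(\rr)$,
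\[
\Big\langle\prod_j\psi_j(y_j)\Big\rangle=\prod_jg'(y_j)^{E_j}\Big\langle\prod_j\psi_j(gy_j)\Big\rangle .
\]
The remaining operators are linear combinations of derivatives of primary ones.
\item If $|y_j|<1$ for $j\le k$ and $|y_j|>1$ for $j>k$, then
\[
\langle\psi_1(y_1)\cdots\psi_n(y_n)\rangle=\sum_ec_e\,\langle e(0)\,\psi_{k+1}(y_{k+1})\cdots\psi_n(y_n)\rangle .
\]
Here $e$ runs over an orthonormal eigenbasis of $H$, the $c_e$ depend only on $\psi_1(y_1),\dots,\psi_k(y_k)$, and the series converges absolutely. In particular the crossing equations hold.
\item There is a primary operator $\cO\ne0$ of dimension $\Delta$ such that
\[
\lim_{x_1,\dots,x_n\to0}\E\prod_jx_j^{-\Delta}\phi(y_j+\ii x_j)=\langle\cO(y_1)\cdots\cO(y_n)\rangle .
\]
\item For all distinct $y_1,\dots,y_4$, writing $\cO_j=\cO(y_j)$,
\[
\langle\cO_1\cO_2\cO_3\cO_4\rangle<\langle\cO_1\cO_2\rangle\langle\cO_3\cO_4\rangle+\langle\cO_1\cO_3\rangle\langle\cO_2\cO_4\rangle+\langle\cO_1\cO_4\rangle\langle\cO_2\cO_3\rangle .
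\]
\end{enumerate}
\end{theorem}

Thus for every $\lambda>0$ and every $\Delta>\frac12$ we obtain a unitary solution of the one-dimensional conformal bootstrap equations in which $\cO$ is not a generalized free field. The correspondence also holds in real time.

\begin{theorem}[See Thm.~\ref{thm:lorentz}]\label{main3}
The moments of $\mu$ are the Schwinger functions of a local, $\SL$-covariant Wightman field $\phi$ on the interior of $X$, with domain $\cD=\bigcap_k\operatorname{Dom}H^k$. After smearing in $t$, the limit
\[
\partial_+\phi(t)=\lim_{\theta\to0}\,(\sin\theta)^{-\Delta}\phi(t,\theta)
\]
exists strongly on $\cD$. It is a conformally covariant field of dimension $\Delta$, whose Schwinger functions are those of $\cO$.
\end{theorem}

The proof has three main steps. First, we bound the thermal partition function by the vacuum two-point function, using a comparison between a cylinder and its double cover. This gives the discrete spectrum. Second, we show that discreteness and reflection positivity alone yield the boundary operators and their OPE. Third, a Cauchy--Schwarz inequality for two copies of the model bounds the connected four-point function away from zero.

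Several ingredients are borrowed. The estimate at large mass adapts the method of Brydges, Fr\"ohlich and Sokal \cite{BFS83}, and the tuning of the mass follows \cite{GJ74,MR76}. The covering inequality is a $\phi^4$ analogue of an Ising inequality of Liu, Panis and Slade \cite[Prop.~1.7]{LPS24}; we prove it with the four-variable method of Ellis and Monroe \cite{EM75}. The passage from reflection positivity to representations and to an OPE goes back to \cite{LM75,Ma77}, and the heuristic picture of the state--operator map in AdS is that of \cite{PPTRV17}. The last step uses Ginibre's rotator positivity \cite{Gi70} and the Aizenman--Graham inequality \cite{AG83}.

\subsection{Outlook}
We treat exact AdS$_2$ and the quartic interaction only, and not the general asymptotically AdS spacetimes of \cite{Wr17}. The natural next case is AdS$_3$, where the ultraviolet part of our argument would have to be replaced. We also do not prove that $\cO$ alone generates $\cH$. Finally, we show that the nonzero dimensions in the even sector are at least $2\Delta$, and we expect this inequality to be strict.

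\subsection{Plan of the paper}
Section \ref{sec:measure} constructs the measure, and Section \ref{sec:spectrum} analyses the spectrum. Section \ref{sec:boundary} constructs the boundary theory and proves that it is not Gaussian. Section \ref{sec:lorentz} treats Lorentzian signature. Appendix \ref{app} states the finite-volume results and correlation inequalities that we quote.

\section{The $\phi^4$ measure on the hyperbolic plane}\label{sec:measure}

\subsection{Notation}
We regard invariant kernels as functions of the distance $r=d(z,z')$. Composition of kernels is written $Q\circ Q'$, and $Q^k$ is a pointwise power. The formula
\[
G_s(r)=\frac1{2\pi}\int_r^\infty\frac{e^{-(s-1/2)u}\,du}{\sqrt{2\cosh u-2\cosh r}}
\]
shows that $G_s$ decreases in $s$, is asymptotic to a positive multiple of $e^{-sr}$, and is bounded by the Bessel function $\mathrm K_0((s-\frac12)r)$. As $r\to0$,
\[
G_1-G_s\to\kappa_s=\frac1{2\pi}\Big(\frac{\Gamma'}{\Gamma}(s)-\frac{\Gamma'}{\Gamma}(1)\Big).
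\]
Hence for
\[
a=a(\sigma):=\sigma(\sigma-1)+3\lambda\kappa_\sigma,
\]
the measure \eqref{measure} describes a field of mass squared $\sigma(\sigma-1)$ with interaction $\frac\lambda4\wick{\phi^4}$ ordered relative to $G_\sigma$.

For $s>\frac12$ we use the norm
\[
\|Q\|_s=\sup_z\int|Q(z,z')|\,(x'/x)^s\,dz'.
\]
It is submultiplicative. By Schur's test it dominates the $L^2$ operator norm of a symmetric kernel. For invariant $Q\ge0$ it equals $2\pi\int Q(r)P_{s-1}(\cosh r)\sinh r\,dr$, where the Legendre function $P_{s-1}(\cosh r)$ increases in $s$ and is comparable to $e^{(s-1)r}$. In particular,
\[
\|G_\sigma\|_s=\big(\sigma(\sigma-1)-s(s-1)\big)^{-1}\ \text{ if }s<\sigma,\qquad \|G_\sigma\|_s=\infty\ \text{ otherwise.}
\]

For open $O\subset\hh$, let $\cP(O)$ be the algebra of polynomials in the $\phi(f)$, $f\in C_c^\infty(O)$. Let $\cA(O)$ be the algebra of functions in $\bigcap_{p<\infty}L^p(\mu)$ that are measurable with respect to these variables. An isometry $g$ acts by $F\mapsto F^g$, where $\phi(z)^g=\phi(gz)$. For the dilation $z\mapsto\epsilon z$ we write $F_\epsilon$. The scalar product of $\cH$ is $([F]\,|\,[F'])=\E[\bar F^\vartheta F']$, so $\|[F]\|\le\|F\|_{L^2}$.

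\subsection{Bounds on the two-point function}
Let $S_{\Lambda,a}$ be the two-point function of $\mu_\Lambda$. By Griffiths' inequality it increases with $\Lambda$ and decreases with $a$. Thus $S_a=\sup_\Lambda S_{\Lambda,a}$ is an invariant kernel, possibly infinite.

\begin{lemma}\label{lem:large}
If $\sigma$ is large enough and $a=a(\sigma)$, then $S_a\le G_\sigma+1$ and $\|S_a\|_{\sigma-1}<\infty$.
\end{lemma}

\begin{proof}
Put $G=G_\sigma$ and $s=\sigma-1$, so that $\|G\|_s=(2\sigma-2)^{-1}$. The Bessel bound gives
\[
\|G(z,\cdot)\|_{L^2}=O(\sigma^{-1}),\qquad\|G^2\|_s+\|G^3\|_s=O(\sigma^{-2}).
\]
For $0\le\eta\le\lambda$, perturb the Gaussian measure with covariance $G$ on all of $\hh$ by $\frac\eta4\int_\Lambda\wick{\phi^4}$, ordered relative to $G$. Let $\tilde S=G+R$ be the resulting two-point function. By Griffiths' inequality, $S_{\Lambda,a}\le\tilde S$ when $\eta=\lambda$.

Set $m=\sup|R|$ and $n=\|\tilde S\|_s$. By \eqref{ibp}, the function $e^{\sigma d(z,\ii)+\sigma d(z',\ii)}R(z,z')$ is bounded and depends continuously on $\eta$ in the supremum norm. So $m$ and $n$ are finite and continuous in $\eta$.

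With $U$ the connected four-point function, one integration by parts gives
\[
R(z,z')=-\eta\int_\Lambda G(z,u)\big(3R(u,u)\tilde S(u,z')+U(u,u,u,z')\big)du .
\]
By \eqref{T} and \eqref{AG} it follows that
\begin{equation}\label{skeleton}
|R|\le G\circ M\circ\tilde S,\qquad M=3\lambda m\,\mathrm{Id}+12\lambda^2\tilde S^3 .
\end{equation}
Suppose that $m\le1$ and $n\le2\|G\|_s$. Then $\tilde S^3\le2G^2(G+1)+2\tilde S$, so $\|M\|_s=O(1)$, uniformly in $\Lambda$ and $\eta$. For large $\sigma$, \eqref{skeleton} gives in turn
\[
n\le\tfrac32\|G\|_s,\qquad\|\tilde S(\cdot,z')\|_{L^2}\le2\|G(\cdot,z')\|_{L^2},\qquad m=O(\sigma^{-2}).
\]
Thus the assumed bounds improve themselves. They hold at $\eta=0$, hence by continuity at $\eta=\lambda$.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $s>\frac12$. The set of $a$ with $\|S_a\|_s<\infty$ is an open half-line $(a_s,\infty)$, where $a_s\ge-\infty$. If $a>a_s$, then:
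\begin{enumerate}
\item $S_a\le G_1+C$, and $S_a-G_1$ is bounded for $r\le1$;
\item $\mu_\Lambda$ converges, with all moments, to an isometry invariant, reflection positive measure $\mu$, and $\E e^{\phi(f)}<\infty$ for all test functions $f$;
\item $S_a$ is smooth for $r>0$, and $S_a(r)\le S_a(r_0)e^{-s(r-r_0)}$ for $r\ge r_0>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{T},
\begin{equation}\label{ode}
0\le-\partial_aS_{\Lambda,a}\le S_{\Lambda,a}\circ S_{\Lambda,a}.
\end{equation}
Hence $\|S_{\Lambda,a}\|_s^{-1}$ is nondecreasing and $1$-Lipschitz in $a$. So is its infimum over $\Lambda$, which is $\|S_a\|_s^{-1}$. This is positive for large $a$ by Lemma \ref{lem:large}, and the first claim follows.

(1) Take $a'=a(\sigma)>a$ with $\sigma$ large, and let $m_\Lambda(b)=\sup_z\|S_{\Lambda,b}(z,\cdot)\|_{L^2}$. Lemma \ref{lem:large} bounds $m_\Lambda(a')$ uniformly in $\Lambda$. By \eqref{ode} and Gr\"onwall's lemma,
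\[
m_\Lambda(a)\le e^{(a'-a)\|S_a\|_s}m_\Lambda(a').
\]
Using \eqref{ode} again, $S_{\Lambda,a}\le S_{a'}+(a'-a)m_\Lambda(a)^2$. This gives the upper bound. The lower bound follows from $S_a\ge S_{\Lambda,a}$ for a fixed large disc $\Lambda$.

(2) Moments with nonnegative test functions increase with $\Lambda$. By \eqref{newman} they are bounded by the Gaussian moments with covariance $S_a$. They therefore converge and determine a measure. The limit does not depend on the exhaustion, so it is invariant. Exhausting by $\vartheta$-symmetric discs gives reflection positivity.

(3) Apply reflection positivity to the points $\ii e^{-\ell}$, $\ell>0$. It shows that the kernel $S_a(\ell+\ell')$ is positive semidefinite. Since $S_a$ is measurable and bounded at infinity, Widder's theorem \cite[Ch.~VI]{Wi41} gives $S_a(r)=\int e^{-Er}d\varpi(E)$ with a positive measure $\varpi$. Finiteness of $\|S_a\|_s$ forces $\operatorname{supp}\varpi\subset[s,\infty)$.
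\end{proof}

We call $a$ \emph{admissible} if $a>a_s$ for some $s>\frac12$. From now on $a$ is admissible, and $S=S_a$.

\subsection{Wick powers}

\begin{lemma}\label{lem:local}
Let $K\Subset K'$ be discs, $k\in\mathbb N$ and $p<\infty$. There is $C$ such that
\[
\|F\|_{L^p(\mu_\Lambda)}\le C\|F\|_{L^2(\mu^0_{K'})}
\]
for all $\Lambda\Supset K'$ and all $F\in\cP(K)$ of degree at most $k$. The same holds for two independent copies of the field.
\end{lemma}

\begin{proof}
In $K'$ write $\phi=\phi_0+h$, where $h$ is the harmonic extension of $\phi|_{\partial K'}$. Each $h(u)$ is an average of $\phi$ against a positive measure. By Proposition \ref{prop:limit}(1), its variance is at most $C(1+|\log d(u,\partial K')|)$. By \eqref{newman}, all moments of $\Theta=(1+\|h\|_{L^8(K')})^4$ are therefore bounded uniformly in $\Lambda$.

Conditionally on the field outside $K'$, the law of $\phi_0$ is proportional to $e^{-V(\phi_0+h)}d\mu^0_{K'}$, where $V$ is the interaction in $K'$. By Jensen's inequality and \eqref{nelson}, the normalized density has $L^2$ norm at most $e^{C\Theta}$.

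On $K$ we have $\phi=\phi_0+\chi h$ for a fixed cutoff $\chi\in C_c^\infty(K')$, and $\|\chi h\|^2_{H^1}\le C\Theta$. By the Cameron--Martin formula, every event $\mathcal E$ depending on the field in $K$ satisfies
\[
\mu_\Lambda(\mathcal E\mid h)\le e^{C\Theta}\mu^0_{K'}(\mathcal E)^{1/4}.
\]
If $\|F\|_{L^2(\mu^0_{K'})}=1$, hypercontractivity gives $\mu^0_{K'}(|F|>w)\le Ce^{-cw^{2/k}}$. Hence $\E_\Lambda[|F|^p\mid h]\le C\Theta^{pk/2}$, and we take the expectation. For two copies, condition on both exterior fields.
\end{proof}

It follows that for $f\in L^2$ with compact support, the Wick powers $\wick{\phi^k}(f)$ exist in every $L^p(\mu)$ as limits of their mollified versions. The approximation is uniform for $f$ in a bounded subset of $L^2(K)$. The same applies to the products $(\wick{\phi^j}\,\wick{\phi'^k})(f)$ formed from two copies. All joint moments of these variables are limits of the finite-volume moments. In particular, $\mu$ satisfies the field equation
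\[
\E\big[F\,\big(\phi((\cL+a)f)+\lambda\wick{\phi^3}(f)\big)\big]=\E[\partial_fF],\qquad F\in\cP(\hh),\ f\in C_c^\infty(\hh).
\]

\section{The spectrum}\label{sec:spectrum}

\subsection{Thermal cylinders}
Let $\cC_\beta=\{0\le\tau<\beta\}\subset\hh$. Fix an interval $I\Subset(0,\pi)$, and let $\cC_{\beta,I}$ be the cylinder obtained by restricting to $\theta\in I$ and making $\tau$ periodic. Denote by $S^\beta$ the two-point function of the model on $\cC_{\beta,I}$, with Dirichlet conditions at the ends of $I$. We view it as a periodic function.

\begin{lemma}\label{lem:cover}
$S^\beta(z,z')\le S^{2\beta}(z,z')+S^{2\beta}(z,e^\beta z')$.
\end{lemma}

\begin{proof}
It suffices to prove this on the lattice \eqref{lattice}. We compare two independent copies of $\cC_{\beta,I}$ with its double cover $\cC_{2\beta,I}$. In both cases, let $\phi^1,\phi^2$ be the fields on the two sheets, and put $p,q=(\phi^1\pm\phi^2)/\sqrt2$. For independent copies the weight is
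\[
\exp\Big(\sum J_{ij}(p_ip_j+q_iq_j)-\sum\big(\tfrac{\lambda_i}8(p_i^4+q_i^4+6p_i^2q_i^2)+\tfrac{a_i}2(p_i^2+q_i^2)\big)\Big).
\]
For the double cover, the only change is that $q_iq_j$ becomes $-q_iq_j$ on the bonds crossing $\tau=0$. The two sides of the claimed inequality are the values of $\langle p_ip_j\rangle$ in the two models.

Take independent samples $(p,q)$ of the first model and $(p',q')$ of the second. Set
\[
\xi=\frac{p'+p}{\sqrt2},\quad\eta=\frac{p'-p}{\sqrt2},\quad\zeta=\frac{q+q'}{\sqrt2},\quad\omega=\frac{q-q'}{\sqrt2}.
\]
The bond terms become $J_{ij}(\xi_i\xi_j+\eta_i\eta_j)$, plus $J_{ij}(\zeta_i\zeta_j+\omega_i\omega_j)$ on ordinary bonds and $J_{ij}(\zeta_i\omega_j+\omega_i\zeta_j)$ on crossing bonds. The site terms are even in each variable, except for $+\frac32\lambda_i\xi_i\eta_i\zeta_i\omega_i$. Expanding the exponential of the bond terms and of this last term shows that every monomial has nonnegative expectation. This applies to $p_i'p_j'-p_ip_j=\xi_i\eta_j+\eta_i\xi_j$.
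\end{proof}

\begin{theorem}\label{thm:trace}
For admissible $a$ and all $\beta>0$,
\begin{equation}\label{trace}
\log\Tr e^{-\beta H}\le\frac12\int_a^\infty db\int_{\cC_\beta}\sum_{k\ne0}S_b(z,e^{k\beta}z)\,dz<\infty .
\end{equation}
\end{theorem}

\begin{proof}
Let $H_I$ be the Hamiltonian on the strip $\theta\in I$, normalized to have lowest eigenvalue $0$ (see Appendix \ref{app}). Put $Z(\beta)=\Tr e^{-\beta H_I}$ and $\mathcal R(\beta)=Z(\beta)^2/Z(2\beta)$. The ratio $\mathcal R$ does not depend on the normalization of $H_I$.

\emph{Step 1: the derivative in $a$.} By the Feynman--Kac formula and Lemma \ref{lem:cover},
\[
-\partial_a\log\mathcal R(\beta)=\int_{\cC_{\beta,I}}(S^\beta-S^{2\beta})(z,z)\,dz\le\int_{\cC_{\beta,I}}S^{2\beta}(z,e^\beta z)\,dz .
\]
Iterating the lemma gives
\[
S^{2\beta}(z,z')\le\sum_{j=0}^{2^n-1}S^{2^{n+1}\beta}(z,e^{2j\beta}z').
\]
Smear both variables with nonnegative functions of $\theta$ and let $n\to\infty$. The operator $H_I$ has a gap, and the field has zero ground state expectation. So the terms decay exponentially in $\min(j,2^n-j)$, uniformly in $n$. They converge to the two-point function of the strip, which is at most $S_a$. Therefore
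\begin{equation}\label{dR}
-\partial_a\log\mathcal R(\beta)\le\int_{\cC_\beta}\sum_{k\text{ odd}}S_a(z,e^{k\beta}z)\,dz .
\end{equation}

\emph{Step 2: $\mathcal R(\beta)\to1$ as $a\to\infty$.} Write $a=a(\sigma)$. Let $Z_0$ and $\E_\beta$ refer to the free field of mass squared $\sigma(\sigma-1)$ on the cylinder. Then
\[
\mathcal R(\beta)=\frac{Z_0(\beta)^2}{Z_0(2\beta)}\cdot\frac{(\E_\beta e^{-V})^2}{\E_{2\beta}e^{-V}},
\]
where $V=\frac\lambda4\int\wick{\phi^4}$ is ordered relative to $G_\sigma$. As $\sigma\to\infty$ we have $Z_0\to1$. The free covariance tends to $0$ in every $L^p$. So does the diagonal of its difference with $G_\sigma$, by the method of images and the maximum principle. Hence $V\to0$ in $L^2$, while $e^{-V}$ stays bounded in $L^2$ by \eqref{nelson}. Both expectations tend to $1$.

\emph{Step 3: summation.} Integrate \eqref{dR} from $a$ to $\infty$, and insert the result in the telescoping series
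\[
\log Z(\beta)=\sum_{n\ge0}2^{-n-1}\log\mathcal R(2^n\beta).
\]
Each nonzero integer is uniquely of the form $2^nk$ with $k$ odd. So $\log Z(\beta)$ is bounded by the middle term of \eqref{trace}, for every $I$.

Now choose $F_1,\dots,F_l\in\cP(D)$ with $[F_j]$ orthonormal. Their Gram matrix and the numbers $([F_j]\,|\,e^{-\beta H}[F_j])$ are limits, as $I\uparrow(0,\pi)$, of the same quantities for $H_I$. Hence
\[
\sum_j([F_j]\,|\,e^{-\beta H}[F_j])\le\liminf_IZ(\beta).
\]
Since $[\cP(D)]$ is dense in $\cH$, the first inequality in \eqref{trace} follows.

\emph{Step 4: finiteness.} The distance $r_k=d(z,e^{k\beta}z)$ satisfies
\[
\sinh(r_k/2)=\sinh(|k|\beta/2)/\sin\theta .
\]
Thus $r_k\ge\beta$ and $e^{-r_k}\le C_\beta e^{-|k|\beta}\sin^2\theta$. Fix $s>\frac12$ with $a>a_s$. For $b\ge a$ choose $s_b\ge s$ with $\|S_b\|_{s_b}<\infty$. By Lemma \ref{lem:large} we can take $s_b\ge\frac12\sqrt b$ for large $b$. Proposition \ref{prop:limit}(3) gives
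\[
S_b(r_k)\le S_a(\beta/2)\,e^{-s_b(r_k-\beta/2)}\le Ce^{-s_b\beta/2}e^{-s|k|\beta}\sin^{2s}\theta .
\]
Since $dz=\sin^{-2}\theta\,d\tau\,d\theta$ and $s>\frac12$, the integral converges.
\end{proof}

\subsection{Symmetry and the physical mass}
Let $P_E$ be the spectral projections of $H$, and let $\cH_{\rm fin}$ be the span of the eigenvectors. The Killing fields of $\hh$ are spanned by
\begin{equation}\label{killing}
\xi_n=e^{n\tau}(\cos n\theta\,\partial_\tau+\sin n\theta\,\partial_\theta),\qquad n=-1,0,1.
\end{equation}
They act on $\cP(D)$ as derivations, which we also denote by $\xi_n$.

Since $\mu$ is invariant and $\vartheta_*\xi_n=-\xi_{-n}$, the operators $L_n[F]=[\xi_nF]$ are well defined. On $[\cP(D)]$ they satisfy
\[
L_0=H,\qquad[L_m,L_n]=(m-n)L_{m+n},\qquad L_{-n}\subset L_n^*,\qquad L_n\epsilon^H=\epsilon^{H+n}L_n .
\]
The last two relations and uniqueness of Laplace transforms give
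\[
(P_{E-n}\psi\,|\,L_n\psi')=(L_{-n}\psi\,|\,P_E\psi').
\]
The eigenspaces are finite dimensional, so $P_E$ maps $[\cP(D)]$ onto its range. Hence $L_nP_E\psi:=P_{E-n}L_n\psi$ defines a unitary $\mathfrak{sl}_2$-module structure on $\cH_{\rm fin}$.

As $H\ge0$, this module is an orthogonal sum of trivial and lowest weight modules. These integrate to unitary representations of $\SL$ \cite{Pu64}. The Casimir operator $H^2-\frac12(L_1L_{-1}+L_{-1}L_1)$ equals $\delta(\delta-1)\ge-\frac14$ on $V_\delta$. Thus $\|L_{\pm1}\psi\|\le C\|(1+H)\psi\|$, and $\cD$ is the space of smooth vectors.

The symmetry $\phi\mapsto-\phi$ splits $\cH$ into an even and an odd subspace.

\begin{proposition}\label{prop:KL}
For admissible $a$ we have $S_a=\sum_\delta\rho_\delta G_\delta$, where $\delta$ runs over the dimensions of odd primaries, $\rho_\delta\ge0$ and $\sum\rho_\delta=1$. Let $\Delta(a)=\min\{\delta:\rho_\delta>0\}$. Then:
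\begin{enumerate}
\item $S_a\le G_{\Delta(a)}$, and $\|S_a\|_s<\infty$ if and only if $s<\Delta(a)$;
\item $H\ge\Delta(a)$ on the odd subspace, and $H\ge2\Delta(a)$ on the even vectors orthogonal to $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\|S\|_s<\infty$, and let $F\in\cP(D)$ be a monomial with nonnegative test functions. If $F$ is odd, then $([F]\,|\,\epsilon^H[F])=O(\epsilon^s)$ by \eqref{newman} and Proposition \ref{prop:limit}(3). If $F$ is even, then \eqref{even} gives $([F]\,|\,\epsilon^H[F])-(\E F)^2=O(\epsilon^{2s})$. This proves (2) with $s$ in place of $\Delta(a)$.

Since $S$ is smooth off the diagonal, $\Psi(z)=[\phi(z)]$ is a smooth function on $D$ with values in the odd part of $\cD$. It satisfies $L_n\Psi=\xi_n\Psi$. Let $\Pi_\delta$ project onto the sum of the copies of $V_\delta$, and consider
\[
S^{(\delta)}(z,z')=(\Psi(\vartheta z)\,|\,\Pi_\delta\Psi(z')),\qquad z\in\vartheta D,\ z'\in D .
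\]
This kernel is annihilated by the Killing fields acting on both variables, so it is locally a function of $r$. The Casimir operator acts on $\Psi$ as $-\cL$. Hence $(\cL+\delta(\delta-1))S^{(\delta)}=0$.

On the imaginary axis, $S^{(\delta)}(r)=\|\Pi_\delta\Psi(\ii e^{-r/2})\|^2$. This is nonnegative and $O(e^{-\delta r})$, and it vanishes unless $\delta\ge s>\frac12$. Therefore $S^{(\delta)}=\rho_\delta G_\delta$ with $\rho_\delta\ge0$.

As $r\to0$ we have $G_\delta/G_1\to1$, and $S/G_1\to1$ by Proposition \ref{prop:limit}(1). Fatou's lemma and then dominated convergence give $\sum\rho_\delta=1$. Statement (1) follows, and (2) follows on letting $s\uparrow\Delta(a)$.
\end{proof}

\begin{theorem}\label{thm:mass}
For every $\Delta>\frac12$ there is an admissible $a$ with $\Delta(a)=\Delta$. The bound \eqref{cardy} holds for every admissible $a$.
\end{theorem}

\begin{proof}
Let $a_*$ be the threshold $a_s$ of Proposition \ref{prop:limit} for $s=\Delta$. For $a>a_*$, Proposition \ref{prop:KL} gives $S_{\Lambda,a}\le G_\Delta$. Hence $\E_\Lambda\wick{\phi^2}(1_\Lambda)$ is bounded above for $a>a_*$. As $a\to-\infty$, this expectation tends to the essential supremum of $\wick{\phi^2}(1_\Lambda)$, which is $+\infty$. So $a_*$ is finite.

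By continuity of $S_{\Lambda,a}$ in $a$, we get $S_{a_*}\le G_\Delta$. Thus $a_*$ is admissible and $\Delta(a_*)\ge\Delta$. Since $\|S_{a_*}\|_\Delta=\infty$, equality holds.

For \eqref{cardy}, insert $S_b\le G_{\Delta(b)}$ in \eqref{trace}. The standard evaluation of the hyperbolic terms in Selberg's trace formula gives
\[
\frac12\int_{\cC_\beta}\sum_{k\ne0}G_\delta(z,e^{k\beta}z)\,dz=\frac\beta{2\delta-1}\sum_{k\ge1}\frac{e^{-k\beta\delta}}{1-e^{-k\beta}} .
\]
A bounded range of $b$ contributes $O(|\log\beta|)$. Fix $\eta>0$. For $b=a(\sigma)$ with $\sigma$ large, we have $\Delta(b)\ge\sigma-1\geq1$ and $db\le(1+\eta)(2\sigma-3)\,d\sigma$. This range contributes at most
\[
(1+\eta)\sum_{k\ge1}\frac1{k(e^{k\beta}-1)}\le(1+\eta)\frac{\pi^2}{6\beta}.\qedhere
\]
\end{proof}

This proves Theorem \ref{main1}. From now on $\Delta=\Delta(a)$.

\section{Boundary operators and holography}\label{sec:boundary}

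\subsection{The state--operator correspondence}
Let $\psi$ be an eigenvector of energy $E$, and let $N>E$. An \emph{$N$-representative} of $\psi$ is a polynomial $F\in\cP(D)$ such that $[F]-\psi$ has spectral support in $[N,\infty)$. Representatives exist because $1_{[0,N)}(H)$ has finite rank and $[\cP(D)]$ is dense.

For an isometry $g$, put
\[
\psi_\epsilon[g]=\epsilon^{-E}(F_\epsilon)^g .
\]
This depends on the field in the half-plane $g(\epsilon D)$, which shrinks to the boundary point $g(0)$.

A \emph{word} is a formal product $Y=B\,\psi_1[g_1]\cdots\psi_n[g_n]$. Here the points $g_j(0)$ are distinct, and $B\in\cA(O)$ for an open set $O$ that accumulates at none of them. The word \emph{lies in $D$} if $O\subset D$ and $|g_j(0)|<1$ for all $j$; words in $\vartheta D$ are defined likewise. We set $Y_{(\epsilon)}=B\prod_j\psi_{j,\epsilon}[g_j]$.

\begin{proposition}\label{prop:words}
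Let $E_j$ be the energy of $\psi_j$, and use $N$-representatives with $N>2\sum E_j$. Then $\langle Y\rangle=\lim_{\epsilon\to0}\E Y_{(\epsilon)}$ exists. If $Y$ lies in $D$, then $[Y]=\lim_{\epsilon\to0}[Y_{(\epsilon)}]$ exists in the norm of $\cH$. Both limits are locally uniform in the $g_j$ and independent of the representatives.
\end{proposition}

\begin{proof}
Fix $\varrho>0$ such that the half-planes $g_j(2\varrho D)$ are disjoint from each other and from $O$. Let $F'\in\cP(D)$ be such that $[F']$ has spectral support in $[N,\infty)$. Let $B'$ depend on the field outside $g_j(\varrho D)$. Invariance and reflection positivity give, for $\epsilon<\varrho$,
\begin{equation}\label{key}
\big|\E[B'\,(F'_\epsilon)^{g_j}]\big|\le\|B'\|_{L^2}\,\big\|(\epsilon/\varrho)^H[F']\big\|\le(\epsilon/\varrho)^N\|B'\|_{L^2}\|[F']\| .
\end{equation}

The difference of two $N$-representatives of $\psi_j$ is such an $F'$. By H\"older's inequality and invariance, the product of the other factors of $Y_{(\epsilon)}$ has $L^2$ norm $O(\prod_{l\ne j}\epsilon^{-E_l})$. So changing one representative changes $\E Y_{(\epsilon)}$ by $O(\epsilon^{N-\sum E_l})$.

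Replacing $\epsilon$ by $c\epsilon$, with $c\in[\frac12,1]$, amounts to replacing each representative $F$ by $c^{-E}F_c$. This is again an $N$-representative. Hence
\[
\E Y_{(\epsilon)}-\E Y_{(c\epsilon)}=O(\epsilon^{N-\sum E_l}),
\]
uniformly in $c$. Summing over dyadic scales gives convergence.

If $Y$ lies in $D$, take $g_j(2\varrho D)\subset D$ and put $Z=Y_{(\epsilon)}-Y_{(c\epsilon)}$. Repeat the estimate with the extra factor $\bar Z^\vartheta$, whose $L^p$ norms are $O(\epsilon^{-\sum E_l})$. This gives $\|[Z]\|^2=O(\epsilon^{N-2\sum E_l})$.
\end{proof}

We write $\psi(y)$ for $\psi[g]$ when $g(z)=z+y$. By construction $[\psi(0)]=\psi$.

Complex conjugation of functions induces a conjugation $\psi\mapsto\bar\psi$ of $\cH$. For a word $Y$ in $\vartheta D$, let $Y^*=\bar B^\vartheta\prod\bar\psi_j[\vartheta g_j]$, which is a word in $D$.

\begin{theorem}\label{thm:ope}
The correlation functions $\langle Y\rangle$ are isometry invariant and smooth in the $g_j$. Inside them,
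\begin{equation}\label{cov}
(L_{-1}\psi)(y)=\partial_y\psi(y),\qquad\psi[g]=g'(0)^E\psi(g(0)),
\end{equation}
the second identity holding for $\psi$ primary of dimension $E$ and $g\in\mathrm{PSL}_2(\rr)$ with $g(0)\ne\infty$. If $Y$ lies in $\vartheta D$ and $Y'$ lies in $D$, then
\begin{equation}\label{ope}
\langle YY'\rangle=([Y^*]\,|\,[Y'])=\sum_e(e\,|\,[Y'])\,\langle Y\,e(0)\rangle ,
\end{equation}
where $e$ runs over an orthonormal eigenbasis of $H$. The series converges absolutely.
\end{theorem}

\begin{proof}
Invariance is inherited from $\mu$. If $F$ is an $N$-representative of $\psi$, then $\xi_nF$ is an $(N-n)$-representative of $L_n\psi$. Moreover $\xi_n(F_\epsilon)=\epsilon^n(\xi_nF)_\epsilon$. Therefore
\[
\frac d{dc}\psi_\epsilon[g\exp c\xi_n]=(L_n\psi)_\epsilon[g\exp c\xi_n].
\]
For large $N$, this passes to the limit by locally uniform convergence. It gives smoothness and the first identity in \eqref{cov}. For primary $\psi$ it shows that $\psi[g\exp c\xi_1]$ is constant in $c$, and that $\psi[g\exp c\xi_0]=e^{cE}\psi[g]$. The second identity follows by writing $g$ as a product of a translation, a dilation and $\exp c\xi_1$.

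The first equality in \eqref{ope} holds at each $\epsilon$, and both vectors converge in norm. Taking $Y'=e(0)$ gives $\langle Y\,e(0)\rangle=([Y^*]\,|\,e)$. The second equality is then Parseval's identity.
\end{proof}

Formula \eqref{ope} contains reflection positivity and the OPE. For $Y'=\psi_1(y_1)\psi_2(y_2)$, the coefficient $(e\,|\,[Y'])=\langle\bar e[\vartheta]\,Y'\rangle$ is a three-point function. If $y_1<y_2<y_3<y_4$, then either of the pairs $\{y_1,y_2\}$ and $\{y_2,y_3\}$ can be moved into $(-1,1)$ by an affine map, with the other two points outside $[-1,1]$. Both expansions therefore converge to the same function, which is the crossing equation. This proves parts (1) and (2) of Theorem \ref{main2}.

Taking $Y'=B$ in \eqref{ope} expands any bulk observable in $D$ in terms of boundary operators.

\subsection{The boundary value of the field}
Since $P_{\Delta-1}\Psi=0$, we have $\partial_yP_\Delta\Psi=L_{-1}P_{\Delta-1}\Psi=0$. By homogeneity,
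\begin{equation}\label{v}
P_\Delta\Psi(z)=x^\Delta v,\qquad\|v\|^2=\lim_{r\to\infty}e^{\Delta r}S(r)>0 .
\end{equation}
The vector $v$ is primary, because $L_1v$ is odd and has energy below $\Delta$. We define $\cO(y)=v(y)$.

Fix $0\le f\in C_c^\infty(D)$ with $\int fx^\Delta dz=1$, and put
\[
\phi_\epsilon[g]=\epsilon^{-\Delta}\int f(z)\,\phi(g(\epsilon z))\,dz .
\]

\begin{proposition}\label{prop:bv}
For $B$ and $g_1,\dots,g_n$ as in a word,
\[
\lim_{\epsilon\to0}\E\Big[B\prod_j\phi_\epsilon[g_j]\Big]=\Big\langle B\prod_jv[g_j]\Big\rangle .
\]
If the word lies in $D$, the corresponding vectors converge in norm. The same holds for $\mu\otimes\mu$, with each factor taken from either copy.
\end{proposition}

\begin{proof}
Choose $N>2n\Delta$. For $\Delta\le E<N$, let $F^{E}$ be a representative of $P_E[\phi(f)]$ of order greater than $2nN$. Then $\phi(f)=\sum_EF^{E}+F'$, where $[F']$ has spectral support in $[N,\infty)$. Expand the product accordingly.

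By \eqref{key}, terms containing $F'$ are $O(\epsilon^{N-n\Delta})$, and the squared norms of the corresponding vectors are $O(\epsilon^{N-2n\Delta})$. By Proposition \ref{prop:words}, each remaining term is $\epsilon^{\sum(E_j-\Delta)}$ times a convergent quantity. Only the term with all $E_j=\Delta$ survives, and $P_\Delta[\phi(f)]=v$.

The argument uses only invariance, reflection positivity, finiteness of moments and discreteness of the spectrum. All of these hold for $\mu\otimes\mu$.
\end{proof}

\subsection{The boundary theory is interacting}
Fix $y_1<y_2<y_3<y_4$, and write $\phi_j=\phi_\epsilon[z\mapsto z+y_j]$. By invariance, $\wick{\phi^2}$ has a constant mean $\varsigma$. Put
\[
\cN=\wick{\phi^2}-\varsigma,\qquad T^\epsilon_{jk}(u)=\E[\phi_j\phi_k\,\cN(u)],\qquad\Gamma^\epsilon_j(u)=\E[\phi_j\,\phi(u)].
\]
By \eqref{T}, $T^\epsilon_{jk}$ is a function, and $0\le T^\epsilon_{jk}\le2\Gamma^\epsilon_j\Gamma^\epsilon_k$.

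\begin{lemma}\label{lem:T}
For $j\ne k$, the functions $T^\epsilon_{jk}$ are uniformly bounded on $\hh$ and converge almost everywhere to a function $T_{jk}\ge0$. Moreover $\int T_{13}T_{24}\,du>0$.
\end{lemma}

\begin{proof}
Since $S\le G_\Delta$, we have $\Gamma^\epsilon_j(u)\le C\epsilon^{-\Delta}e^{-\Delta d(u,y_j+\ii\epsilon)}$. Also $d(y_j+\ii\epsilon,y_k+\ii\epsilon)\ge2|\log\epsilon|-C$. The triangle inequality gives the uniform bound.

Let $\gamma_{jk}$ be the geodesic joining $y_j$ and $y_k$. Every point off $\gamma_{jk}$ is separated from $y_j,y_k$ by some geodesic, which we use as the mirror for reflection positivity. On one side, $[\phi_j\phi_k]$ converges in norm by Proposition \ref{prop:bv}. On the other side, \eqref{T} gives $\|[\cN(h)]\|\le C\|h\|_{L^1}$ for $h$ supported in a fixed compact set. So $T^\epsilon_{jk}$ converges in $L^\infty_{\rm loc}(\hh\setminus\gamma_{jk})$.

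The limit satisfies $\int T_{jk}h=\langle\cN(h)\cO(y_j)\cO(y_k)\rangle$. By \eqref{cov} it is invariant under translations along $\gamma_{jk}$. Thus it is a function of the signed distance $\varrho_{jk}$ to $\gamma_{jk}$.

Next apply \eqref{AG} with the last two points equal to $w$:
\[
2\Gamma^\epsilon_j(w)\Gamma^\epsilon_k(w)\le T^\epsilon_{jk}(w)+6\lambda\int T^\epsilon_{jk}(u)\,S(u,w)^2\,du .
\]
We have $S(\cdot,w)\in L^2$ because $\Delta>\frac12$. This and the uniform bound justify both the infinite-volume limit and the limit $\epsilon\to0$. By \eqref{v}, the left side has a strictly positive limit. Hence $T_{jk}$ does not vanish almost everywhere.

Finally, $\gamma_{13}$ and $\gamma_{24}$ cross. In the hyperboloid model, $\sinh\varrho_{13}$ and $\sinh\varrho_{24}$ are linear coordinates on the plane orthogonal to the crossing point. So $(\varrho_{13},\varrho_{24}):\hh\to\rr^2$ is a diffeomorphism, and Fubini's theorem gives the last claim.
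\end{proof}

\begin{theorem}\label{thm:nongauss}
The connected four-point function $U^\partial(y_1,\dots,y_4)$ of $\cO$ is strictly negative.
\end{theorem}

\begin{proof}
Choose a disc $K$ with $\int_KT_{13}T_{24}>0$. Let $\phi'$ be an independent copy of $\phi$, and set $\Phi=e^{\ii\pi/4}(\phi+\ii\phi')$. Then
\[
\re\Phi^4=6\phi^2\phi'^2-\phi^4-\phi'^4,
\]
and this expression is unchanged by Wick ordering. Define
\[
A=\re(\Phi_1\Phi_2\Phi_3\Phi_4),\qquad M=\frac\lambda{16}\int_K\re\Phi^4,\qquad W=\frac\lambda2\int_K\cN\cN' .
\]
We claim that
\begin{equation}\label{CS}
\E[AW]^2\le\E[A]\;\E[A(W^2+M)] .
\end{equation}
By Lemma \ref{lem:local} and the lattice approximation, it suffices to prove this for the measures \eqref{lattice}.

We have $\phi^4+\phi'^4=\frac34|\Phi|^4-\frac14\re\Phi^4$. So the joint weight is a positive function of the moduli $|\Phi_i|$, multiplied by
\[
\exp\Big(\sum J_{ij}\re\bar\Phi_i\Phi_j+\sum\tfrac{\lambda_i}{16}\re\Phi_i^4\Big).
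\]
The variable $M$ is the part of the last sum that lies in $K$. Expand the exponential and integrate over the phases. Every monomial in $\Phi,\bar\Phi$ yields a nonnegative function of the moduli. Let $n$ denote the order in $M$. We obtain a positive measure $\pi$ on pairs $(n,|\Phi|)$ such that, for every polynomial $F$ in the moduli,
\[
\E[A\,M^kF]=\int n(n-1)\cdots(n-k+1)\,F\,d\pi .
\]
Since $8\phi^2\phi'^2=|\Phi|^4+\re\Phi^4$, we have $W=M+F$ for such an $F$. Thus
\[
\E[A]=\int d\pi,\qquad\E[AW]=\int(n+F)\,d\pi,\qquad\E[A(W^2+M)]=\int(n+F)^2d\pi ,
\]
and \eqref{CS} is the Cauchy--Schwarz inequality.

We now evaluate the three terms. Expanding,
\[
A=-\phi_1\phi_2\phi_3\phi_4-\phi_1'\phi_2'\phi_3'\phi_4'+\sum\phi_j\phi_k\phi_l'\phi_m',
\]
where the sum is over the six subsets $\{j,k\}$, and $\{l,m\}$ is the complement. Hence $\E[A]\to-2U^\partial$ as $\epsilon\to0$.

Since $\E\cN=0$, the first two terms of $A$ do not contribute to $\E[AW]$. Mollifying the Wick squares and using Lemma \ref{lem:local}, we find
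\[
\E[AW]=\frac\lambda2\sum\int_KT^\epsilon_{jk}T^\epsilon_{lm}\ \ge\ \lambda\int_KT^\epsilon_{13}T^\epsilon_{24}\ \longrightarrow\ \lambda\int_KT_{13}T_{24}>0 .
\]
Finally, $\E[A(W^2+M)]$ is nonnegative, and it stays bounded by Proposition \ref{prop:bv} applied to $\mu\otimes\mu$. So \eqref{CS} forces $U^\partial<0$.
\end{proof}

\section{The Lorentzian theory}\label{sec:lorentz}

For $h\in C_c^\infty(0,\pi)$, let $\phi(h)=\int\phi(e^{\ii\theta})h(\theta)\,d\theta$ be the time-zero field. The singularity of $S$ is logarithmic, so $\phi(h)\in\cA(D)\cap\cA(\vartheta D)$. Multiplication by the $\phi(h)$ therefore defines commuting symmetric operators on $[\cA(D)]$.

\begin{lemma}\label{lem:energy}
For $0<\tau\le1$,
\[
\|e^{-\tau H}\phi(h)e^{-\tau H}\|\le C\tau^{-\Delta}\int|h|\sin^\Delta\theta\,d\theta,\qquad\|\phi(h)e^{-\tau H}\|\le C_h\tau^{-\Delta}.
\]
\end{lemma}

\begin{proof}
We use the method of multiple reflections. Let $Q=e^{-\tau H}\phi(h)e^{-\tau H}$ and $\psi=[F]$, where $F\in\cP(D)$ has degree $k$. For $m$ a power of $2$, repeated use of the Schwarz inequality gives
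\[
\|Q\psi\|\le\|\psi\|^{1-1/m}\|Q^m\psi\|^{1/m}.
\]
The number $\|Q^m\psi\|^2$ is the expectation of $2m$ translates of $\phi(h)$ at spacing $2\tau$, together with two copies of $F$. Apply \eqref{newman}. First choose the partners of the fields in the two copies of $F$, and then pair the remaining fields from left to right. This gives $\|Q^m\psi\|^2\le Cm^{2k}\Sigma^m$, where $\Sigma$ is the sum over $j\ge1$ of the covariances of $\phi(|h|)$ with its translates by $2j\tau$. Letting $m\to\infty$ gives $\|Q\|^2\le\Sigma$.

Now $S(r)\le C\sinh(r/2)^{-2\Delta}$. For points at time separation $2j\tau$ we have $\sinh^2(r/2)\ge(j\tau)^2/(\sin\theta\sin\theta')$. Since $2\Delta>1$, the sum over $j$ converges, and the first bound follows.

The same argument with $\phi(h)^2$ in place of $\phi(h)$ gives $\|e^{-\tau H}\phi(h)^2e^{-\tau H}\|\le\E\phi(|h|)^2+2\Sigma$. This is the second bound.
\end{proof}

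\begin{theorem}\label{thm:lorentz}
The forms $\phi(t,\theta)=e^{\ii tH}\phi(\theta)e^{-\ii tH}$ define a field with the properties stated in Theorem \ref{main3}. Moreover, part (3) of Theorem \ref{main2} holds.
\end{theorem}

\begin{proof}
\emph{Existence.} Fix $k>\Delta$ and write $(1+H)^{-k}$ as a Laplace transform. Lemma \ref{lem:energy} then shows that the time-zero field is given by forms $\phi(\theta)$ on $\cD$ with
\begin{equation}\label{formbound}
\|(1+H)^{-k}\phi(\theta)(1+H)^{-k}\|\le C\sin^\Delta\theta .
\end{equation}
After smearing in $t$, commutators with $H$ become derivatives of the test function. Hence the smeared field maps $\cD$ continuously to itself.

By construction, for $z_j=e^{\tau_j+\ii\theta_j}$ with $\tau_1>\dots>\tau_n$,
\begin{equation}\label{schwinger}
\E\prod_j\phi(z_j)=\big(\Omega\,\big|\,\phi(\theta_1)e^{-(\tau_1-\tau_2)H}\phi(\theta_2)\cdots\phi(\theta_n)\Omega\big).
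\end{equation}
So the Wightman functions continue analytically to the moments of $\mu$. In the same way, the vectors generated from $\Omega$ in real time continue to a total set of Euclidean vectors. Thus $\Omega$ is cyclic.

\emph{Covariance.} Put $\phi(z)=e^{\tau H}\phi(\theta)e^{-\tau H}$. Apply the invariance of $\mu$ to $\E[\bar F^\vartheta\phi(z)F']$, with $F,F'\in\cP(\epsilon D)$ and $\epsilon<|z|<\epsilon^{-1}$. This gives $[L_n,\phi(z)]=\xi_n\phi(z)$ as forms. Taking rescaled representatives for $F,F'$ and letting $\epsilon\to0$, we obtain the same identity on $\cH_{\rm fin}$.

On $\cH_{\rm fin}$ both sides are finite sums of exponentials in $\tau$, so we may set $\tau=\ii t$. By \eqref{killing}, the fields $\ii\xi_0$, $\ii(\xi_1+\xi_{-1})$ and $\xi_1-\xi_{-1}$ then become a basis of the real Killing fields of $X$. By \eqref{formbound} the identity extends to $\cD$. It shows that matrix elements of $\phi(t,\theta)$ are smooth in the interior of $X$, and it integrates to covariance under $\SL$.

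\emph{Locality.} For $\psi,\psi'\in\cD$, consider the distribution $c(p,p')=(\psi\,|\,[\phi(p),\phi(p')]\psi')$. By the second bound in Lemma \ref{lem:energy}, it is continuous in $(t,t')$ with values in distributions in $(\theta,\theta')$. It vanishes at $t=t'=0$. By covariance the same holds for $c(gp,gp')$, continuously in $g\in\SL$. Hence the pullback of $c$ under
\[
(g,\theta,\theta')\longmapsto\big(g(0,\theta),g(0,\theta')\big),\qquad\theta\ne\theta',
\]
is zero. This map is a submersion onto the set of spacelike separated pairs, so $c$ vanishes there.

\emph{Boundary value.} Let $F,F'\in\cP(D)$, and take $\varrho>0$ small. Reflection positivity across the geodesic $|z-1|=\varrho$ gives a vector $w\in\cH$ such that, for small $\theta$,
\[
([F]\,|\,\phi(\theta)[F'])=\big(w\,\big|\,\Psi((e^{\ii\theta}-1)/\varrho)\big).
\]
By \eqref{v} and discreteness of the spectrum, $x^{-\Delta}\Psi(z)\to v$ as $z\to0$ nontangentially. So these matrix elements converge after division by $\sin^\Delta\theta$.

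By \eqref{formbound} and density, the operators
\[
(\sin\theta)^{-\Delta}(1+H)^{-k}\phi(\theta)(1+H)^{-k}
\]
converge weakly as $\theta\to0$. Since $(1+H)^{-1}$ is compact, they converge in norm once $k$ is increased by one. This gives the existence of $\partial_+\phi$ as a strong limit on $\cD$.

If $g\in\SL$ acts on the boundary by $t\mapsto g(t)$, then $\sin\theta(gp)/\sin\theta(p)\to g'(t)$ as $p\to(t,0)$. Hence $\partial_+\phi$ is covariant with dimension $\Delta$.

Finally, norm convergence and \eqref{schwinger} show that $\E\prod_jx_j^{-\Delta}\phi(y_j+\ii x_j)$ converges as all $x_j\to0$, locally uniformly in distinct $y_j=e^{\tau_j}>0$. The limit is $\prod y_j^{-\Delta}$ times the Schwinger function of $\partial_+\phi$ at $(\tau_1,\dots,\tau_n)$. Averaging against $f$ and using Proposition \ref{prop:bv} identifies it with $\langle\prod\cO(y_j)\rangle$. Translation invariance removes the condition $y_j>0$.
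\end{proof}

\appendix
\section{Finite volume and correlation inequalities}\label{app}

\subsection{Finite volume}
In the coordinates $(\tau,\theta)$, the measure \eqref{measure} is a flat half-Dirichlet $P(\phi)_2$ measure with bounded, position-dependent coefficients. The same is true of its analogue on $\cC_{\beta,I}$. We use the following standard results \cite{GRS75,GRS76,Si74,GJ87,HK74}. Some are stated in these references for constant coefficients; the proofs are unchanged for bounded ones.

\emph{Stability} \cite[Thm.~8.6.2]{GJ87}. Let $V=\int\wick{P}$ on a fixed bounded region, where $P=\sum_{j\le4}c_j(u)\phi^j$ and $c_4$ lies between two positive constants. Wick ordering is here relative to the covariance $C$ of the Gaussian measure. Then
\begin{equation}\label{nelson}
\log\E_Ce^{-V}\le\mathrm{const}\,\Big(1+\sum_{j<4}\|c_j\|_{L^{4/(4-j)}}^{4/(4-j)}\Big).
\end{equation}
By the conditioning inequality of \cite{GRS75}, the bound is uniform over covariances below a fixed one.

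Integration by parts gives, for the interacting two-point function,
\begin{equation}\label{ibp}
(S-C)(z,z')=\E\big[\wick{P'}(C_z)\,\wick{P'}(C_{z'})-\wick{P''}(C_zC_{z'})\big],\qquad C_z=C(z,\cdot).
\end{equation}
In particular $S-C$ is bounded and continuous.

\emph{Lattice approximation.} The measures have the Markov property, and they are reflection positive when the region is symmetric. They are limits of ferromagnetic lattice measures proportional to
\begin{equation}\label{lattice}
\exp\Big(\sum_{\{i,j\}}J_{ij}\phi_i\phi_j-\sum_i\big(\tfrac{\lambda_i}4\phi_i^4+\tfrac{a_i}2\phi_i^2\big)\Big)\prod_id\phi_i,\qquad J_{ij},\lambda_i\ge0 .
\end{equation}
All joint moments of smeared fields and Wick monomials converge, also for two independent copies. By \eqref{ibp}, the two-point functions converge in every $L^p$ with $p<\infty$. The inequalities below therefore pass to the continuum, with $\sum_u\lambda_u$ replaced by $\lambda\int du$.

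\emph{Hamiltonian.} For $I\Subset(0,\pi)$, the model on $\rr\times I$ has a semibounded self-adjoint Hamiltonian $H_I$ with a simple ground state. The operators $e^{-\beta H_I}$ are trace class, and the $e^{-\beta H_I}\phi(h)e^{-\beta H_I}$ are bounded. By the Feynman--Kac formula, thermal correlations are those of the measure on $\cC_{\beta,I}$. Ground state correlations are the limits of those on the rectangles $(-l,l)\times I$ as $l\to\infty$.

\subsection{Correlation inequalities}
For the measures \eqref{lattice}, write $\phi_A=\prod_{i\in A}\phi_i$, with repetitions allowed. Let $S$ and $U$ be the connected two- and four-point functions, and let a semicolon denote truncation.

Griffiths' inequalities state that $\langle\phi_A\rangle\ge0$ and $\langle\phi_A;\phi_B\rangle\ge0$. Newman's Gaussian inequality \cite{Ne75} is
\begin{equation}\label{newman}
\langle\phi_A\rangle\le\sum_{\text{pairings of }A}\ \prod_{\text{pairs }\{i,j\}}S_{ij}.
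\end{equation}
Together they give
\begin{equation}\label{T}
0\le\langle\phi_i\phi_j;\phi_u^2\rangle=2S_{iu}S_{ju}+U_{ijuu}\le2S_{iu}S_{ju}.
\end{equation}
For $|A|$ and $|B|$ even, the Lebowitz inequalities give \cite[\S4.3]{GJ87}
\begin{equation}\label{even}
\langle\phi_A;\phi_B\rangle\le\sum_{\substack{A'\subset A,\ B'\subset B\\|A'|,\,|B'|\text{ odd}}}\langle\phi_{A'}\phi_{B'}\rangle\langle\phi_{A\setminus A'}\phi_{B\setminus B'}\rangle .
\end{equation}

Finally, we use
\begin{equation}\label{AG}
0\le-U_{ijkl}\le6\sum_u\lambda_u\,\langle\phi_i\phi_j;\phi_u^2\rangle\,S_{uk}S_{ul}.
\end{equation}
This is the $\phi^4$ form of the Aizenman--Graham inequality \cite{AG83}; see also \cite[Ch.~12]{FFS92}. For Ising ferromagnets, with constants that are not optimal, that inequality reads
\[
-U_{ijkl}\le2\sum_{u,w}J_{uw}\langle\sigma_i\sigma_j;\sigma_u\sigma_w\rangle S_{wk}S_{wl}+2S_{ij}(S_{ik}S_{il}+S_{jk}S_{jl}).
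\]
To deduce \eqref{AG} when all $\lambda_u>0$, use the Simon--Griffiths approximation \cite{SG73}
\[
\phi_u\approx(3\lambda_u)^{-1/4}n^{-3/4}\sum_{\alpha=1}^n\sigma_{u\alpha}.
\]
The couplings are $(1+o(1))/n$ within a block and $O(n^{-3/2})$ between blocks. Sum the Ising inequality over the four external blocks, with these normalizations. The bonds within blocks give the right side of \eqref{AG} in the limit. The bonds between blocks and the last term contribute $O(n^{-1/2})$. Sites with $\lambda_u=0$ are covered by continuity.

\end{document}
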